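\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1.05in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{Sobolev improving for averages over rough convex curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Averages over a smooth non-degenerate curve in $\R^n$ are known to map $L^p$ to $L^p_{1/p}$ for $2n-2<p<\infty$. We show that neither smoothness nor non-degeneracy is needed. The estimate holds for $2n-2\le p<\infty$, critical exponent included, on every convex arc whose torsion $\tau$, defined almost everywhere, satisfies $1/\tau\in L^q$ for some $q>1/(p-n)$. Neither of the thresholds $2n-2$ and $1/(p-n)$ can be lowered. For each $q$ we also find the optimal regularity for all $p\ge2$, up to endpoints.
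\end{abstract}

\maketitle

\section{Introduction}

Fix $n\ge3$. Given finite positive Borel measures $\sigma_1,\dots,\sigma_n$ on $[0,1]$ without atoms, define $\gamma\colon[0,1]\to\R^n$ by
\begin{equation}\label{arc}
\gamma_k(s):=\int_{0<s_k<\dots<s_1<s}d\sigma_k(s_k)\cdots d\sigma_1(s_1),\qquad 1\le k\le n.
\end{equation}
A \emph{convex arc} is the image of such a curve under an invertible affine map. Lebesgue measures give the moment curve. In general, \eqref{arc} is the classical integral representation of complete Chebyshev systems; see \cite{Zal}. For $\chi$ of bounded variation, set
\[
A_\gamma f(x):=\int_0^1 f(x-\gamma(s))\,\chi(s)\,d\sigma_1(s).
\]
Convolution with arclength is of this form. We define the \emph{torsion} by
\[
\tau:=\frac{d\sigma_2}{d\sigma_1}\cdots\frac{d\sigma_n}{d\sigma_1},
\]
using the densities of the absolutely continuous parts. On a smooth arc, $\tau$ is comparable to the product of the $n-1$ Frenet curvatures.

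\begin{theorem}\label{main}
Let $2n-2\le p<\infty$ and let $\gamma$ be a convex arc in $\R^n$. If
\begin{equation}\label{hyp}
\int_0^1\tau^{-q}\,d\sigma_1<\infty
\end{equation}
for some $q>1/(p-n)$, then
\[
\|A_\gamma f\|_{L^p_{1/p}(\R^n)}\lesssim_{p,\gamma,\chi}\|f\|_{L^p(\R^n)}.
\]
\end{theorem}

For smooth curves with $\det(\gamma',\dots,\gamma^{(n)})\neq0$, and for $p>2n-2$, this inequality is known. The case $n=3$ is due to Pramanik and Seeger \cite{PS}, in combination with \cite{BD}. Beltran, Guo, Hickman and Seeger \cite{BGHS} proved the case $n=4$ and conjectured the general one. Ko, Lee and Oh \cite{KLO} proved that conjecture for curves of class $C^{2n}$, and deduced results for smooth curves of finite type. These papers do not reach $p=2n-2$.

In Theorem~\ref{main} the curve need not be twice differentiable. Each of its curvatures may vanish on a dense set, be unbounded, or have a singular part. The method also gives the following bounds for the remaining pairs $(p,q)$.

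\begin{theorem}\label{range}
Let $\gamma$ be a convex arc satisfying \eqref{hyp} for some $q>0$, and let $2\le p<\infty$. Then $A_\gamma$ maps $L^p$ to $L^p_\alpha$ whenever
\[
\alpha<\alpha(p,q):=\min\Big\{\frac1p,\ \frac1n\Big(\frac12+\frac1p\Big),\ \frac q{1+nq}\Big\}.
\]
\end{theorem}

\begin{proposition}\label{nec}
Let $2\le p<\infty$ and $q>0$. If $A_\gamma$ maps $L^p$ to $L^p_\alpha$ for all $\chi$ and all convex arcs satisfying \eqref{hyp}, then $\alpha\le\alpha(p,q)$. In particular, $\alpha=1/p$ requires $p\ge2n-2$ and $q\ge1/(p-n)$.
\end{proposition}

Thus the range of $p$ in Theorem~\ref{main} is exact. We do not decide the borderline case $q=1/(p-n)$.

As in \cite{KLO}, we induct on the number of derivatives of the phase which may vanish together. As in \cite{PS}, we combine rescaling with the approximation of a cone by a cylinder. The decoupling theorem of \cite{BDG}, which underlies \cite{BGHS,KLO}, does not apply to our curves. We replace it by two estimates obtained by counting sign changes. One is a version of the square function estimate of \cite{GGPRY}. The other extends to higher dimensions the interlacing argument of Cushman, Demeter and Wu \cite{CDW1,CDW2}. At $p=2n-2$ we also split a square function in frequency, in the spirit of the high--low method \cite{GWZ,GMW}. One part gains by orthogonality and is absorbed. The other is controlled by local $L^2$ estimates (Proposition~\ref{bil}).

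\subsection{Corollaries}

\begin{corollary}
Let $2n-2\le p<\infty$. Convolution with arclength on a compact curve $\gamma$, times a density of bounded variation, maps $L^p$ to $L^p_{1/p}$ in each of the following cases.
\begin{enumerate}[a)]
\item $\gamma$ is non-degenerate and of class $C^n$.
\item $\gamma(s)=(s,\dots,s^{n-1},g(s))$, where $g^{(n-1)}$ is continuous and increasing, and its almost everywhere derivative satisfies $1/g^{(n)}\in L^q$ for some $q>1/(p-n)$.
\item $\gamma$ is smooth, regular and of maximal type less than $p$.
\end{enumerate}
\end{corollary}

\begin{proof}
For b), take $\sigma_n=dg^{(n-1)}$ and Lebesgue measure for the other $\sigma_j$. For a) and c), work on a short arc to one side of a point. Choose coordinates with $\gamma_1=s$ and $\gamma_k=s^{a_k}(1+o(1))$, where $1=a_1<\dots<a_n$. Let $\mathcal W_j$ be the Wronskian of $\gamma_1',\dots,\gamma_j'$, with $\mathcal W_0=1$. P\'olya's factorisation gives \eqref{arc}, up to an affine map, with $d\sigma_1=ds$ and $d\sigma_j=\mathcal W_j\mathcal W_{j-2}\mathcal W_{j-1}^{-2}\,ds$. These densities are comparable to $s^{a_j-a_{j-1}-1}$, so $\tau\sim s^{a_n-n}$.
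\end{proof}

\subsection*{Outline of the paper}
In \S\ref{s:model} we reduce to uniform estimates for model curves, and \S\ref{s:nec} proves Proposition~\ref{nec}. The decoupling inequalities and the basic decomposition are set out in \S\ref{s:aux}. The non-critical and critical exponents are treated in \S\ref{s:non} and \S\ref{s:crit}. The decoupling inequalities are proved in \S\ref{s:dec}, and the appendix deals with sums over dyadic frequencies.

\subsection*{Notational conventions}
We write $\spec f=\supp\hat f$ and work a priori with $L^2$ functions of bounded spectrum. Fix a smooth even $\psi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $\psi_0=\psi$ and $\psi_k=\psi(2^{-k}\cdot)-\psi(2^{1-k}\cdot)$ for $k\ge1$. Implicit constants may depend on $n$, on the exponents and on a parameter $B$, but never on the model curve. Exponents denoted by $C$ depend only on $n$ and $q$. Throughout,
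\[
\beta:=\frac q{1+nq},
\]
so that the condition $q>1/(p-n)$ reads $1/p<\beta$.

\section{Reduction to model curves}\label{s:model}

\subsection{Model curves}
A \emph{model curve} is a curve \eqref{arc} with $d\sigma_j=w_j\,ds$, where $w_1=1$ and each $w_j$ is smooth and positive with integral at most $1$. For such a curve put
\[
A_If(x):=\int_If(x-\gamma(s))\,ds,\qquad A:=A_{[0,1]},\qquad d\nu:=\tau^{-q}ds,\qquad \cN:=\nu([0,1])^{1-n\beta}.
\]
H\"older's inequality gives
\begin{equation}\label{holder}
|E|\le\nu(E)^{1-n\beta}\prod_{j=1}^n\sigma_j(E)^\beta .
\end{equation}
In particular $\cN\ge1$. Define $\eta_j(s,\xi)$ by
\begin{equation}\label{ode}
\partial_s\eta_{j-1}=w_j\eta_j\quad(2\le j\le n),\qquad\partial_s\eta_n=0,\qquad\eta_j(0,\xi)=\xi_j .
\end{equation}
Then $\eta_1=\langle\gamma',\xi\rangle$, each $\eta_j$ is a linear form in $\xi_j,\dots,\xi_n$, and $\max_j|\eta_j(s,\xi)|\sim|\xi|$. Taylor's formula takes the form
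\begin{equation}\label{taylor}
\eta_i(t,\xi)=\sum_{j\ge i}\Gamma_{ij}(s,t)\,\eta_j(s,\xi),\qquad\Gamma_{ii}=1,\quad\Gamma_{ij}(s,t)=\int_s^t\Gamma_{i+1,j}(s,\cdot)\,d\sigma_{i+1}.
\end{equation}
By Rolle's theorem, a non-constant $\eta_j(\cdot,\xi)$ takes each value at most $n-j$ times, counted with multiplicity.

\begin{lemma}\label{chain}
Fix $\xi\ne0$.
\begin{enumerate}[a)]
\item For $a_1,\dots,a_n>0$, the set $E_j:=\{s:|\eta_{j-1}|\le a_{j-1},\ |\eta_j|>a_j\}$ is a union of $O(1)$ intervals, and $\sigma_j(E_j)\lesssim a_{j-1}/a_j$. Outside $\bigcup_{j>i}E_j$, the bound $|\eta_i|\le a_i$ implies $|\eta_j|\le a_j$ for all $j\ge i$.
\item Consider non-overlapping intervals $I$ with $\sigma_j(I)\ge\kappa$ for $2\le j\le n$. All but $O(1)$ of them satisfy $\inf_I|\eta_1|\gtrsim\kappa^{n-1}|\xi|$.
\item If every $\eta_j$ has the same strict sign at the two endpoints of an interval, then all the $\eta_j$ are monotone and non-vanishing on it.
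\end{enumerate}
\end{lemma}

\begin{proof}
The zero count bounds the number of components of $E_j$. On each component $\eta_j$ has constant sign, and integrating \eqref{ode} gives a). For b), take $a_j=c(c\kappa)^{n-j}|\xi|$ with $c$ small. Then the $E_j$ cover $\{|\eta_1|\le a_1\}$ and $\sigma_j(E_j)<\kappa$. So an interval $I$ which meets $E_j$ contains one of its boundary points. Part c) follows by downward induction on $j$.
\end{proof}

\subsection{Rescaling}
Let $I=[a,a+\ell_1]$, and choose $\ell_j\in[\sigma_j(I),1]$ for $j\ge2$. The weights $\tilde w_j(t)=\ell_1\ell_j^{-1}w_j(a+\ell_1t)$ define a model curve $\tilde\gamma$, and
\begin{equation}\label{resc}
\tilde\eta_j(t,\tilde\xi)=\ell_1\cdots\ell_j\,\eta_j(a+\ell_1t,\xi),\qquad
\ell_1\tilde\cN=\nu(I)^{1-n\beta}(\ell_1\cdots\ell_n)^\beta .
\end{equation}
Here the linear map $\xi\mapsto\tilde\xi$ is defined by the first identity at $t=0$. Up to a translation, this change of variables turns $A_I$ into $\ell_1\tilde A$. If $\ell_2=\dots=\ell_n=1$ we call the rescaling \emph{isotropic}. In that case $|\tilde\xi|\sim\ell_1|\xi|$, and $\ell_1^{1-\alpha}\tilde\cN\le\cN$ for $\alpha\le\beta$.

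\subsection{The reduction}
For the exponents $p$ and $\alpha\geq0$ in Theorems~\ref{main} and~\ref{range}, it suffices to prove
\begin{equation}\label{goal}
\||D|^\alpha Af\|_p\lesssim\cN\|f\|_p\qquad\text{for all model curves.}
\end{equation}
Indeed, isotropic rescaling then gives the same bound for every $A_I$. Given a convex arc, an affine map makes each $\sigma_j$ a probability measure. Convolve these measures on $\R/\Z$ with a smooth positive approximate identity $\varphi$, obtaining densities $v_j$. By H\"older's inequality,
\[
v_1\prod_{j\ge2}(v_j/v_1)^{-q}\le\varphi*(\tau^{-q}\sigma_1).
\]
So the new curves, parametrised by their first coordinate, are model curves with $\cN$ uniformly bounded. As there are no atoms, the distribution functions and the curves converge uniformly in the original parameter. Passing to the limit handles $\chi=\one_{[t,1]}$, uniformly in $t$. Integrating against $d\chi(t)$ handles general $\chi$.

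\section{Necessary conditions}\label{s:nec}

\begin{proof}[Proof of Proposition~\ref{nec}]
By \cite[Proposition 1.2]{BGHS}, $L^p\to L^p_\alpha$ boundedness for a smooth non-degenerate curve forces $\alpha\le\min\{\frac1p,\frac1n(\frac12+\frac1p)\}$. Next let $n<a<n+1/q$. Take $d\sigma_n=s^{a-n}ds$, Lebesgue measure for the other $\sigma_j$, and $\chi=1$. Then \eqref{hyp} holds and $\gamma_n=cs^a$. At $(0,\dots,0,\lambda)$ the multiplier of $A_\gamma$ has size comparable to $\lambda^{-1/a}$ for large $\lambda$. Since $L^p$ multipliers are bounded, $\alpha\le1/a$. Let $a\to n+1/q$.
\end{proof}

\section{Initial reductions and auxiliary results}\label{s:aux}

\subsection{Polyhedral projections}
Call a set \emph{polyhedral} if it is a Boolean combination of $O_n(1)$ half-spaces. The corresponding Fourier projection is bounded on $L^r(\ell^2)$ for $1<r<\infty$. Suppose $O(K)$ polyhedral sets $P_I$ have bounded overlap almost everywhere. Interpolating between $L^2$ and a large exponent gives, for $2\le r<\infty$, $\eps>0$ and $\ell^2$-valued functions,
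\begin{equation}\label{flat}
\Big\|\sum_I\one_{P_I}(D)g_I\Big\|_r\lesssim K^{1-2/r+\eps}\Big(\sum_I\|g_I\|_r^r\Big)^{1/r},\qquad
\Big(\sum_I\|\one_{P_I}(D)g\|_r^r\Big)^{1/r}\lesssim K^\eps\|g\|_r .
\end{equation}

\subsection{Decoupling inequalities}
Let $2\le L\le n$ and $d=L-1$. Given $\kappa,\rho>0$, call an interval $I$ \emph{good} if $\sigma_j(I)\ge\kappa$ for $2\le j\le L$, and \emph{bad} otherwise. Put
\[
\Omega_I:=\Big\{\xi:\ \sup_{t\in[0,1]}|\eta_L(t,\xi)-1|\le\rho,\quad\min_{s\in I}\max_{j\le d}|\eta_j(s,\xi)|\le2\rho\Big\}.
\]

\begin{lemma}\label{thin}
Let $d\ge2$, and let $\rho$ be sufficiently small in terms of $\kappa$. Consider $O(K)$ non-overlapping good intervals and functions with $\spec g_I\subset\Omega_I$. Then, with constants independent of $\kappa$ and $\rho$,
\[
\Big\|\sum_Ig_I\Big\|_{2d}\lesssim\Big\|\Big(\sum_I|g_I|^2\Big)^{1/2}\Big\|_{2d},\qquad
\Big\|\sum_Ig_I\Big\|_{2d+2}\lesssim_\eps K^{1/2+\eps}\max_I\|g_I\|_{2d+2}.
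\]
\end{lemma}

For a family $F=(F_s)_{s\in[0,1]}$ and $0\le b<1/d$, define
\[
\|F\|_{p,b,L}:=\Big(\int_0^1\big(\|F_s\|_p\,(w_2\cdots w_L)(s)^{-b}\big)^r\,ds\Big)^{1/r},\qquad\frac1r=1-db .
\]
By H\"older's inequality this increases with $b$ and with $L$. In particular it dominates $\int\|F_s\|_p\,ds$.

\begin{theorem}\label{dec}
Let $1/p<b<1/d$ and $B\ge1$. Suppose that every $\xi\in\spec F_s$ satisfies
\[
|\xi|\le B,\qquad\max_{j\le L}|\eta_j(s,\xi)|\ge1/B,\qquad|\eta_1(s,\xi)|\le\omega_1,\qquad|\eta_2(s,\xi)|\le\omega_2 .
\]
Then $\|\int F_s\,ds\|_p\lesssim\cC\,\|F\|_{p,b,L}$ in the following cases, for all sufficiently small $c\ge0$ and $\eps>0$.
\begin{enumerate}[a)]
\item $2d<p<\infty$ and $\cC=\omega_1^{1/p}(\omega_1+\omega_2)^c$.
\item $p=2d\ge4$ and $\cC=\omega_1^{1/p}\mu^{-\eps}(\omega_1\mu^{-d}+\omega_2\mu^{1-d})^c$, provided that on $\spec F_s$
\[
\omega_1\mu^{-d}+\sum_{j\le d}\mu^{j-L}|\eta_j(s,\xi)|\ge1 .
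\]
\end{enumerate}
\end{theorem}

Both results are proved in \S\ref{s:dec}.

\subsection{Level sets}
Partition $[0,1]$ into finitely many sets $S$, indexed by powers of two $M,W_2,\dots,W_n$. On $S$ we require that $W_j\le w_j<2W_j$, and that the uncentred maximal function of $\tau^{-q}+\sum_{j=1}^nw_j$ lie in $(M/2,M]$. Then $M\ge2$ and $M^{-C}\le W_j\le M$, so there are $O((\log M)^n)$ sets for each $M$. Also $W_j|S|\le1$.

Fix $b<\beta$, with $b>1/p$ when proving Theorem~\ref{main}, and put $\tau_S=W_2\cdots W_n$. Both $\tau_S^{-q}|S|$ and $M|S|$ are $O(\nu([0,1]))$. In particular $|S|\le|S|^{1-n\beta}\lesssim\cN M^{n\beta-1}$. Hence, for some $c_0\in(0,1/2]$,
\begin{equation}\label{NS}
\cN_S:=\tau_S^{-b}|S|^{1-nb}\lesssim\cN^{b/\beta}|S|^{1-b/\beta}\lesssim\cN M^{-c_0}.
\end{equation}
If an interval $J$ meets $S$, then \eqref{holder} gives
\begin{equation}\label{reg}
M^{-C}|J|\le\sigma_j(E)\le M|J|\qquad\text{for }E\subset J\text{ with }|E|\ge|J|/n .
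\end{equation}
Dividing the interval between $s$ and $t$ into $n$ equal parts, we deduce that
\begin{equation}\label{Gamma}
M^{-C}\le\frac{\Gamma_{ij}(s,t)}{(t-s)^{j-i}}\le M^C\qquad\text{if }s\in S\text{ or }t\in S.
\end{equation}

\subsection{Decomposition of the multiplier}
For dyadic $\delta\le1/2$, let $\Theta_\delta$ consist of the intervals $\theta=[t_\theta-\delta,t_\theta+\delta]\subset[0,1]$ with $t_\theta\in\delta\Z$. Call $\theta$ \emph{interior} if $0,1\notin\theta$. Let $\varphi_\theta$ be the piecewise linear hat function on $\theta$, of height $1$.

For $\theta'\in\Theta_{2\delta}$ we have $\varphi_{\theta'}=\sum_{\theta\in\Theta_\delta}c_{\theta'\theta}\varphi_\theta$, with coefficients $\frac12,1,\frac12$ on the three intervals $\theta\subset\theta'$. We call $\theta'$ a \emph{parent} of these intervals. For interior $\theta$, one has $\sum_{\theta'}c_{\theta'\theta}=1$.

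By John's theorem there is a Euclidean norm $N_\theta$ in $(\xi_2,\dots,\xi_n)$ comparable to $\delta\int_\theta|\eta_2|\,d\sigma_2$. For $k\ge0$ define
\[
m_{\theta,k}(\xi):=\psi_k\big(\delta\eta_1(t_\theta,\xi)\big)\Big(\psi(N_\theta(\xi))-\sum_{\theta'}c_{\theta'\theta}\psi(N_{\theta'}(\xi))\Big)\int e^{-i\langle\gamma(s),\xi\rangle}\varphi_\theta(s)\,ds .
\]
The sums telescope, so $A=\sum_{\delta,\theta,k}m_{\theta,k}(D)$. On $\supp m_{\theta,k}$ we have
\begin{gather}
\int_\theta|\eta_2|\,d\sigma_2\lesssim\delta^{-1},\qquad\sup_\theta|\eta_1|\lesssim2^k\delta^{-1},\label{W1}\\
\int_{\theta'}|\eta_2|\,d\sigma_2\gtrsim\delta^{-1}\quad\text{for some parent $\theta'$, if $\theta$ is interior.}\label{W2}
\end{gather}

Given $S$, $k$ and $B\ge1$, write
\[
R:=2^kMB,\qquad P_\delta(t):=\delta^{-1}(1+|t|/\delta)^{-3}.
\]
Extend $\gamma$ to $\R$ by its tangent lines at $0$ and $1$. Call a multiplier \emph{adapted at $s$} if it is the Fourier transform of a measure $\cK$ with the following two properties:
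\begin{itemize}
\item the image of $|\cK|$ under $z\mapsto z_1$ has density $O(2^{-k}P_\delta(z_1-s))$;
\item $\int|z-\gamma(z_1)|\,d|\cK|(z)\lesssim R^C\delta^2$.
\end{itemize}
These properties survive convolution with a measure on $\{z_1=0\}$ of mass $O(1)$ and first moment $O(R^C\delta^2)$.

\begin{lemma}\label{packet}
The kernel of $m_{\theta,k}$ has mass $O(4^{-k}\delta)$. For fixed $k,\delta$, the supports of the $m_{\theta,k}$ overlap $O(2^k)$ times. If $s\in S\cap\theta$ and $\xi\in\supp m_{\theta,k}$, then:
\begin{enumerate}[a)]
\item $\delta^{-1}m_{\theta,k}$ is adapted at $s$;
\item $\max_j\delta^j|\eta_j(s,\xi)|\le R^C$, and $\max_{j\ge2}\delta^j|\eta_j(s,\xi)|\ge R^{-C}$ if $\theta$ is interior;
\item $|S\cap\theta|^n\,\tau_S\,|\xi|\lesssim2^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g(t,\xi)=\eta_1(t,\xi)-\eta_1(t_\theta,\xi)$, which is a linear form in $\xi_2,\dots,\xi_n$. Two integrations by parts give
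\[
\eta_1(t_\theta,\xi)^2\int e^{-i\langle\gamma,\xi\rangle}\varphi_\theta=\int e^{-i\langle\gamma,\xi\rangle}\big(-\varphi_\theta''+ig'\varphi_\theta+2ig\varphi_\theta'+g^2\varphi_\theta\big),
\]
where $\varphi_\theta''$ is a measure of mass $4/\delta$. Let $N$ be $N_\theta$ or the norm of a parent, and let $N^*$ be its dual norm. Testing on an $N$-orthonormal basis gives $\int_\theta N^*(g')\,dt\lesssim\delta^{-1}$. Hence $N^*(g)\lesssim\delta^{-1}$ on $\theta$.

The product of $\psi(N)$ with at most two linear forms of dual norm $1$ has a kernel on $\{z_1=0\}$ of mass $O(1)$. If $\theta$ meets $S$, its first moment is $O(M\delta^2)$, since $N(\xi)\lesssim M\delta^2|\xi|$. For $k\ge1$ write $\psi_k(y)=4^{-k}y^2\tilde\psi(2^{-k}y)$ with $\tilde\psi\in C_c^\infty$. For $k=0$ omit the integrations by parts.

It follows that the kernel of $m_{\theta,k}$ is dominated by $O(4^{-k}\delta)$ times an average of point masses at
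\[
z=\gamma(t)+y\gamma'(t_\theta)+z',\qquad t\in\theta,\quad z'_1=0.
\]
Here $y$ has a rapidly decaying density at scale $2^{-k}\delta$, independent of $t$ and $z'$. This proves the mass bound. Moreover $z_1=t+y$, and if $\theta$ meets $S$ then $|z-\gamma(z_1)|\lesssim|z'|+M|y|(|y|+\delta)$. This proves a).

For the overlap, truncate $\eta_1(\cdot,\xi)$ at heights $\pm C2^k/\delta$. The truncation has total variation $O(2^k/\delta)$, since $\eta_1$ has $O(1)$ intervals of monotonicity. By \eqref{W1} and \eqref{W2}, it varies by $\gtrsim1/\delta$ on a parent of each interior $\theta$ with $\xi\in\supp m_{\theta,k}$. The parents have bounded overlap.

For b), use Lemma~\ref{chain} a) with $a_1=C2^k/\delta$ and $a_j=M^Ca_{j-1}/\delta$. By \eqref{reg}, the sets $E_j$ do not cover $\theta$. So $|\eta_j|\le a_j$ for all $j$ at some point of $\theta$. Now \eqref{taylor} and \eqref{Gamma} give the upper bound at $s$. The same two formulas and \eqref{W2} give the lower bound.

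For c), put $l=|S\cap\theta|$ and take instead $a_j=Ca_{j-1}/(lW_j)$, which increases with $j$. Then $|S\cap E_j|<l/n$, so $|\xi|\lesssim a_n\lesssim2^k/(l^n\tau_S)$.
\end{proof}

We therefore have
\begin{equation}\label{decomp}
A=A^\partial+\sum_{S,k,\delta}\int_ST_s^{k,\delta}\,ds,\qquad
T_s^{k,\delta}:=\sum_{\theta\in\Theta_\delta\text{ interior},\ \theta\ni s}|\theta|^{-1}m_{\theta,k}(D),
\end{equation}
where $A^\partial$ collects the non-interior intervals. If $\supp m_{\theta,k}$ meets $\{|\xi|\gtrsim\lambda\}$, then c) and \eqref{NS} give
\[
\delta\le\sum_S|S\cap\theta|^{nb}|S|^{1-nb}\lesssim(2^k/\lambda)^b\cN .
\]
Each scale has at most two non-interior intervals, so
\begin{equation}\label{bdry}
\|A^\partial f\|_p\lesssim\cN\lambda^{-b}\|f\|_p\qquad\text{if }|\xi|\gtrsim\lambda\text{ on }\spec f.
\end{equation}

Interpolating between the overlap bound on $L^2$ and the mass bound on $L^\infty$ gives
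\[
\Big(\int_0^1\|T_s^{k,\delta}f\|_p^p\,ds\Big)^{1/p}\lesssim2^{-k}\delta^{1/p}\|f\|_p,\qquad p\ge2.
\]
Hence, by H\"older's inequality, for $1/p<b<1/n$,
\begin{equation}\label{input}
\|(\one_S(s)T_s^{k,\delta}f)_s\|_{p,b,n}\lesssim2^{-k}\delta^{1/p}\,\tau_S^{-b}|S|^{1-nb}\|f\|_p .
\end{equation}

\section{The non-critical case}\label{s:non}

From now on $f=(f_\lambda)$ denotes a finitely supported sequence of functions, indexed by a set $\lambda_02^\Z$. We write
\[
|f|=\Big(\sum_\lambda|f_\lambda|^2\Big)^{1/2},\qquad\|f\|=\||f|\|_p,\qquad U_If=(\lambda^{1/p}A_If_\lambda)_\lambda,\qquad U=U_{[0,1]}.
\]

\begin{proposition}\label{super}
Let $2\le L\le n$, $2L-2<p<\infty$ and $1/p<\beta$. Suppose that $|\xi|\le B\lambda$ and $\max_{j\le L}|\eta_j(s,\xi)|\ge\lambda/B$ for all $\xi\in\spec f_\lambda$ and $s\in I$. Then $\|U_If\|\lesssim\cN\|f\|$.
\end{proposition}

By Littlewood--Paley theory, the case $L=n$ proves Theorem~\ref{main} for $p>2n-2$.

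\begin{proof}
By isotropic rescaling we may take $I=[0,1]$, and after doubling $B$ we may take $\lambda_0=1$. The terms with $\lambda<1$ are trivial, and \eqref{bdry} handles $A^\partial$.

Fix $S$, $k$ and $X=\lambda\delta^2$ in \eqref{decomp}. By Lemma~\ref{packet} b), only $X\ge R^{-C}$ occurs. After dilating by $\lambda$, Theorem~\ref{dec} a) applies with
\begin{equation}\label{omegas}
\omega_1=C2^k/(\lambda\delta),\qquad\omega_2=R^C/(\lambda\delta^2).
\end{equation}
Together with \eqref{input} and \eqref{NS}, it gives
\[
\lambda^{1/p}\Big\|\int_ST_s^{k,\delta}f_\lambda\,ds\Big\|_p\lesssim\cN R^{-c_0}(R^C/X)^c\|f_\lambda\|_p .
\]
By Lemma~\ref{packet}, the multiplier of this operator is $O(\delta)$, and its kernel satisfies $[\cK]\lesssim R^C\delta^2$ in the notation of the appendix. So Lemma~\ref{prs} applies with $\mathsf B=R^C(1+X)$. It combines the different $\lambda$ at the cost of a factor $O(\log R+|\log X|)$. For small $c$, the resulting bounds sum over $X,k,S$ to $O(\cN)$.
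\end{proof}

\begin{proof}[Proof of Theorem~\ref{range}]
Compose $\int_ST_s^{k,\delta}ds$ with a smooth cutoff to $|\xi|\sim\lambda\ge1$. The resulting operator has $L^p$ norm
\[
O\big(2^{-k/2}\lambda^{-\alpha}\tau_S^{-b}|S|^{1-nb}\big)
\]
in each of three cases:
\begin{itemize}
\item $\alpha=b=0$ and $2\le p\le\infty$, by the mass bound;
\item $\alpha=b=1/n$ and $p=2$, by the overlap bound and Lemma~\ref{packet} c);
\item $\alpha=1/p<b<1/n$ and $p>2n-2$, by Theorem~\ref{dec} a) with $c=0$ and \eqref{input}.
\end{itemize}
By interpolation the bound holds for all $0\le\alpha<\alpha(p,q)$, with some $b<\beta$ close to $\alpha$. By \eqref{W2}, only $\delta\gtrsim1/\lambda$ occurs. Summing, and using \eqref{NS} and \eqref{bdry}, we bound $A$ at frequency $\lambda$ by $O(\cN\lambda^{-\alpha}\log(2\lambda))$. Since $\alpha<\alpha(p,q)$ is arbitrary, \eqref{goal} follows.
\end{proof}

\section{The critical case}\label{s:crit}

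In this section $L=n$, $d=n-1$, $p=2d$ and $1/p<b<\beta$.

\subsection{Reduction to a quadratic estimate}
Let $G(I,B)$ be the set of $\zeta$ such that every $\eta_j(\cdot,\zeta)$ has the same strict sign at both endpoints of $I$, and $|\eta_1(\cdot,\zeta)|\ge B^{-1}\max_i|\zeta_i|$ at both endpoints. This set is polyhedral. By Lemma~\ref{chain} c), these properties hold throughout $I$.

\begin{proposition}\label{bil}
Suppose that $\xi_n\ge\lambda/B$ and $|\xi|\le B\lambda$ on $\spec f_\lambda$. Then $u=U_If$ satisfies
\[
\big\|\one_{G(I,B)}(D)\,|u|^2\big\|_{d}\lesssim\cN\|f\|\big(\|u\|+\cN\|f\|\big).
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main} for $p=2n-2$, assuming Proposition~\ref{bil}]
Let $K$ be large. Choose $\kappa\le1/K$ with $\kappa^{\beta-1/p}\le K^{-2}$, and then $\rho\ll\kappa^n$ small enough for Lemma~\ref{thin}. Constants depending on these choices are written $C_K$.

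For an interval $J$ with left endpoint $a$, let $\Pi_J$ act on $f_\lambda$ by the multiplier $\prod_{j<n}\psi(\eta_j(a,\xi)/\rho\lambda)$. This operator is bounded on $L^p(\ell^2)$. Call $J$ \emph{short} if $\sigma_j(J)\ll\rho$ for all $j$. Suppose $J$ is short and $|\xi|\lesssim\lambda$ on $\spec f_\lambda$. On the spectra of $(1-\Pi_J)f$ we then have $\max_{j<n}|\eta_j|\ge\rho\lambda/2$ throughout $J$. Proposition~\ref{super} with $L=n-1$ gives
\begin{equation}\label{short}
\|U_J(1-\Pi_J)f\|\le C_K\cN\|f\| .
\end{equation}

Call $f$ \emph{admissible} if successive indices of its non-zero terms have ratio at least $1/\rho$, and
\[
|\xi_n-\lambda|\le\rho\lambda,\qquad|\xi_j|\le2\xi_n\quad(j<n)\qquad\text{on }\spec f_\lambda .
\]
It suffices to bound $U$ on admissible sequences. Indeed, let $f$ be a Littlewood--Paley decomposition and partition $[0,1]$ into short intervals. By \eqref{short}, only $U_J\Pi_Jf$ remains. Rescale $J$ isotropically, cut the range of $\xi_n/\lambda$ into small intervals, and sort $\log_2\lambda$ into residue classes. After relabelling, and conjugating if $\xi_n<0$, we obtain $C_K$ admissible sequences.

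Let $\cD$ be the best constant in $\|Uf\|\le\cD\cN\|f\|$, over all model curves and all admissible $f$ with indices below a fixed bound. It is finite, and we estimate it independently of that bound.

\smallskip\noindent\textit{Rescaling.}
Partition $[0,1]$ into $O(K)$ intervals $I=[a,a']$ with $\sigma_j(I)\le1/K$ for all $j$ and $\nu(I)\le\nu([0,1])/K$. Put $\ell_1=|I|$, and $\ell_j=\max\{\sigma_j(I),\kappa\}$ for $j\ge2$. Let $P_I$ be the polyhedral cone
\[
|\eta_j(a,\xi)|\le2\ell_{j+1}\cdots\ell_n\xi_n\quad(j<n),\qquad\eta_{n-1}(a,\xi)\le\kappa\xi_n,\qquad\eta_{n-1}(a',\xi)\ge-\kappa\xi_n .
\]
By \eqref{taylor}, $\Omega_I\subset P_I$. Since $\eta_{n-1}(s,\xi)=\xi_{n-1}+\xi_n\sigma_n([0,s])$, the cones of the good intervals have bounded overlap.

Put $f_I=\one_{P_I}(D)f$ and $u_I=U_If_I$. The rescaling \eqref{resc} makes $f_I$ admissible, with indices $\ell_1\cdots\ell_n\lambda$. Thus
\[
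\|u_I\|\le\cD\,\nu(I)^{1-n\beta}(\ell_1\cdots\ell_n)^{\beta-1/p}\|f_I\| .
\]
Using the choice of $\kappa$, and \eqref{flat} for the good intervals, we obtain
\begin{equation}\label{goodbad}
\sum_{I\text{ bad}}\|u_I\|\lesssim K^{-1}\cD\cN\|f\|,\qquad
\Big(\sum_{I\text{ good}}\|u_I\|^p\Big)^{1/p}\lesssim K^{-1+n/p+\eps}\cD\cN\|f\| .
\end{equation}
Partition each $I$ into short intervals $J$, and put $u_I^\circ=\sum_{J\subset I}U_J\Pi_Jf$. Its $\lambda$ component has spectrum in $\lambda\Omega_I$. Since $\Pi_Jf=\Pi_Jf_I$, \eqref{short} gives
\begin{equation}\label{circ}
\Big\|Uf-\sum_Iu_I^\circ\Big\|+\sum_I\|u_I-u_I^\circ\|\le C_K\cN\|f\| .
\end{equation}

\smallskip\noindent\textit{Passing to a square function.}
We claim that
\begin{equation}\label{sq}
\Big\|\sum_{I\text{ good}}u_I^\circ\Big\|^2\lesssim\Big\|\sum_{I\text{ good}}|u_I^\circ|^2\Big\|_d .
\end{equation}
It suffices to sum over every second good interval. Write $H=|\sum_Iu_I^\circ|^2$ and $g=\sum_I|u_I^\circ|^2$. Then $H=g+\sum_\lambda Z_\lambda$, where $Z_\lambda=\sum_{I\ne I'}u^\circ_{I,\lambda}\overline{u^\circ_{I',\lambda}}$.

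On $\spec Z_\lambda$ we have $\kappa\lambda/2\le|\zeta_{n-1}|\le2\lambda$, and these ranges lie in disjoint unions of dyadic intervals. Also $\sum_\lambda|Z_\lambda|\le H+g$, and Lemma~\ref{thin} gives $\sum_\lambda\|Z_\lambda\|_d^d\lesssim\|g\|_d^d$. By Littlewood--Paley theory,
\[
\Big\|\sum_\lambda Z_\lambda\Big\|_d\lesssim\Big\|\sum_\lambda|Z_\lambda|\Big\|_d^{1/2}\big\|\sup_\lambda|Z_\lambda|\big\|_d^{1/2}\lesssim\|H+g\|_d^{1/2}\|g\|_d^{1/2}.
\]
This implies \eqref{sq}.

\smallskip\noindent\textit{Absorption.}
Let $G_I=G(I,C\kappa^{1-n})$. By Lemma~\ref{chain} b) and the zero count, the complements of the $G_I$ for good $I$ have bounded overlap almost everywhere. Split $|u_I|^2$ in frequency according to $G_I$. Apply \eqref{flat} and \eqref{goodbad} outside $G_I$, and Proposition~\ref{bil} on $G_I$. Since $2(1-n/p)=1-1/d$, we get
\[
\Big\|\sum_{I\text{ good}}|u_I|^2\Big\|_d\lesssim\big(K^{-1/d+3\eps}\cD^2+C_K(\cD+1)\big)\cN^2\|f\|^2 .
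\]
With \eqref{goodbad}--\eqref{sq}, this yields $\cD^2\lesssim K^{-1/d+3\eps}\cD^2+C_K(\cD+1)$. Taking $\eps$ small and then $K$ large bounds $\cD$.
\end{proof}

It remains to prove Proposition~\ref{bil}. After rescaling isotropically and enlarging $B$, we may assume that $I=[0,1]$ and $\lambda_0=1$. The set $G(I,B)$ becomes a polyhedral set $G$ such that
\begin{equation}\label{G}
|\eta_1(s,\zeta)|\ge|\zeta|/B\quad\text{and}\quad\eta_{n-2}(s,\zeta)\ne0\qquad\text{for all }\zeta\in G,\ s\in[0,1].
\end{equation}

\subsection{Decomposition of the symbols}
Fix $\lambda\ge1$ and a term $(S,k,\delta)$ of \eqref{decomp}. Let $\mu_0$ be the least power of two with $\lambda\mu_0^{n-1}\delta\ge1$. For dyadic $\mu\ge\mu_0$, put
\[
\Psi_\mu(s,\xi)=\prod_{j=2}^{n-1}\psi\Big(\frac{\eta_j(s,\xi)}{\lambda\mu^{n-j}}\Big),\qquad\chi_{\mu_0}=\Psi_{\mu_0},\qquad\chi_\mu=\Psi_\mu-\Psi_{\mu/2}\quad(\mu>\mu_0).
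\]
Multiply the symbol of $T_s^{k,\delta}$ by $\chi_\mu$, and by a smooth cutoff to $1/(2B)\le\xi_n/\lambda\le2B$ which equals $1$ on $\spec f_\lambda$. Integrating over $S$ gives a \emph{piece}, to which we attach the parameters
\[
\Lambda:=\lambda\mu^{n-1}\ge\delta^{-1},\qquad X:=\lambda\mu^{n-2}\delta^2 .
\]
Discard the pieces whose symbols vanish on $\{|\xi|\le B\lambda\}$. On the support of a remaining symbol, with $s\in S$,
\begin{gather}
|\eta_j(s,\xi)|\le R^C\lambda\mu^{n-j}\qquad(1\le j\le n),\label{upper}\\
\max_{2\le j<n}(\mu/2)^{j-n}|\eta_j(s,\xi)|\ge\lambda\qquad\text{if }\mu>\mu_0,\label{lower}\\
\delta\le R^C\mu,\qquad X\ge R^{-C},\qquad\mu\le R^C.\label{par}
\end{gather}
Here \eqref{upper} for $j=1$ follows from \eqref{W1}. Lemma~\ref{packet} b) gives $\lambda\delta^n\le R^C\le R^C\Lambda\delta$, which is the first bound in \eqref{par}. Its lower bound and \eqref{upper} give the second. The third follows from \eqref{lower}, or from \eqref{W2} if $\mu=\mu_0$. By \eqref{par}, the new symbols are still adapted at $s$.

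A constant $C_1$ will be fixed in Lemma~\ref{support}, and $C_2$ is much larger than $C_1$. Call a piece \emph{principal} if
\[
\mu\le R^{-C_2}\qquad\text{and}\qquad X\le\mu^{-1/4}.
\]
Write $u=u'+u''$, where $u'$ is the contribution of the principal pieces.

\begin{lemma}\label{err}
$\|u''\|\lesssim\cN\|f\|$.
\end{lemma}

\begin{proof}
The indices $\lambda<1$ and the operator $A^\partial$ are handled as in \S\ref{s:non}. Fix $S,k,\mu,X$. Theorem~\ref{dec} b) applies with \eqref{omegas} and with $\mu/2$ in place of $\mu$, by \eqref{lower} or the minimality of $\mu_0$. By \eqref{par}, we have $\omega_1\mu^{-d}+\omega_2\mu^{1-d}\le R^C/X$. Now use \eqref{input}, \eqref{NS}, and Lemma~\ref{prs} with $\mathsf B=R^C(1+X\mu^{2-n})$. The pieces with these parameters contribute at most a constant times
\[
\cN R^{-c_0}\mu^{-\eps}(R^C/X)^c\big(\log R+|\log X|+|\log\mu|\big)\|f\| .
\]
Take $\eps=c/16$, with $c$ small in terms of $c_0$ and $C_2$. The bounds then sum both over $\mu>R^{-C_2}$ and over $X>\mu^{-1/4}$.
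\end{proof}

Split each principal symbol once more, using the cutoffs $\psi_i(M\delta^2\eta_2(s,\xi))$, and put $Y=2^i/M$. Then $M^{-1}\le Y\le R^C$, and the symbols remain adapted. For $\pi=(S,k,X,Y)$, let $u_{\pi,\Lambda}$ be the part of $u'$ with parameters $\pi$ and $\Lambda$. It contains at most one piece for each $\lambda$, and different $\lambda$ have different $\mu$. For $j\ge0$ put
\[
u_{<j}:=\sum_\pi\ \sum_{\Lambda\le R^{-C_1}2^j}u_{\pi,\Lambda},\qquad u_{\ge j}:=u'-u_{<j}.
\]

\subsection{Fourier localisation}
Let $\Delta_j=\psi_j(|D|)$.

\begin{lemma}\label{support}
If $C_1$ is large, then $\one_G(D)\Delta_j|u_{<j}|^2=0$ for all $j\ge0$.
\end{lemma}

\begin{proof}
Since $\Lambda\ge1$, we have $u_{<0}=0$. Let $j\ge1$. Take $(s,\xi)$ and $(s',\xi')$ in the supports of two symbols from $u_{<j}$ with the same $\lambda$, and mark the parameters of the second with primes. Suppose that $\zeta=\xi-\xi'$ satisfies $|\zeta|\ge2^{j-1}$. We show that $\zeta\notin G$. Let $C_0$ be a large constant.

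\smallskip\noindent\textbf{Case 1:} $|s-s'|>\max\{R^{C_0}\mu,\,R'^{C_0}\mu'\}$. Expand $\eta_{n-2}(s',\xi)$ about $s$ by \eqref{taylor}. We may apply \eqref{Gamma} with either level set, so
\[
\Gamma_{n-2,n}(s,s')\,\xi_n\ge\min\{R,R'\}^{-C}\lambda|s-s'|^2 .
\]
By \eqref{upper}, the other two terms are at most $R^{C-C_0}\lambda|s-s'|^2$ in size. Likewise $|\eta_{n-2}(s',\xi')|\le R'^{C-C_0}\lambda|s-s'|^2$. Hence $\eta_{n-2}(s',\zeta)>0$. By symmetry $\eta_{n-2}(s,\zeta)<0$, so the second condition in \eqref{G} fails.

\smallskip\noindent\textbf{Case 2:} $|s-s'|\le R^{C_0}\mu$, after interchanging the symbols if necessary. By \eqref{taylor} and \eqref{upper}, with $C$ depending on $C_0$,
\[
|\eta_1(s',\zeta)|\le R^C\Lambda+R'^C\Lambda'\le2^j\big(R^{C-C_1}+R'^{C-C_1}\big).
\]
Since $R,R'\ge2B$, the first condition in \eqref{G} fails when $C_1$ is large.
\end{proof}

\subsection{Estimating the localised pieces}
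Let $\E_j$ denote averaging over the dyadic cubes of side $2^{-j}$.

\begin{lemma}\label{local}
There is $c>0$ such that, for all $h\in\Z$ with $2^h\ge R^{-C_1}$,
\[
\Big(\sum_{j\ge0}\big\|\E_j|u_{\pi,2^{j+h}}|^2\big\|_d^d\Big)^{1/p}\lesssim\cN R^{-c_0/2}(1+X+2^h)^{-c}\|f\| .
\]
\end{lemma}

\begin{proof}
Put $v_\Lambda=\Lambda^{-1/p}u_{\pi,\Lambda}$. As $\lambda^{1/p}=\Lambda^{1/p}\mu^{-1/2}$, its $\lambda$ component is
\[
\mu^{-1/2}\int_S\cK_{\lambda,s}*f_\lambda\,ds,
\]
where $\widehat{\cK}_{\lambda,s}$ is adapted at $s$. We estimate this operator on $L^2(\ell^2)$ and on $L^\infty(\ell^2)$, with no restriction on the spectra of the $f_\lambda$.

\smallskip\noindent\textit{The $L^2$ bound.}
Fix $\lambda$ and $\xi$. By \eqref{W1}, the points $s\in S\cap\theta$ at which the $\theta$ term of $\widehat\cK_{\lambda,s}(\xi)$ is non-zero have measure
\[
\lesssim\delta\min\{1,(YW_2)^{-1}\}\le\delta(YW_2)^{-1/2}.
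\]
For $Y=1/M$ this is trivial, as $W_2\le M$. By Lemma~\ref{packet}, the multiplier of the $\lambda$ component is therefore
\begin{equation}\label{mult}
O\big(2^{-k}\mu^{-1/2}\delta(YW_2)^{-1/2}\big)=O\big(2^{-k}X^{1/2}(\Lambda YW_2)^{-1/2}\big).
\end{equation}

We claim that only $O(\log R)$ values of $\mu$ contribute at $\xi$. Let $\mu$ be the least of them, attained at $s$. Let $\mu'$ be another, attained at $s'$, with parameters $\Lambda',\delta'$. We show that
\begin{equation}\label{alt}
\mu'\le R^C\mu\qquad\text{or}\qquad1\le\Lambda'\delta'\le R^C .
\end{equation}
If $\mu'$ is the value of $\mu_0$ for $\delta'$, the second alternative holds. Otherwise \eqref{lower}, \eqref{upper} and \eqref{taylor} give $\mu'\le R^C(\mu+|s-s'|)$. Suppose $\mu'/\mu$ exceeds a large power of $R$. Then $|s-s'|\ge R^{-C}\mu'$, and the last term dominates the expansion of $\eta_1(s',\xi)$ about $s$. Thus $R^{-C}\Lambda'\le|\eta_1(s',\xi)|\lesssim2^k/\delta'$, which proves \eqref{alt}. Since $(\Lambda'\delta')^2=X\lambda\mu'^n$, the claim follows. Consequently
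\begin{equation}\label{L2}
\sum_\Lambda\Lambda\|v_\Lambda\|_2^2\lesssim4^{-k}(\log R)\frac X{YW_2}\|f\|_2^2 .
\end{equation}

\smallskip\noindent\textit{The $L^\infty$ bounds.}
Assume $|f|\le1$, and let $Q$ be a cube of side $r=2^h/\Lambda\le1$. We claim that, for every $\eps>0$,
\begin{equation}\label{Linf}
\fint_Q|v_\Lambda|^2\lesssim4^{-k}\,l\,|S|^{1-\eps},\qquad l=\Big(\frac Y{XW_3\cdots W_n}\Big)^{1/(n-2)} .
\end{equation}
We also claim that one may take $l=X^{-1/(n-5/2)}$ when $X$ exceeds a large power of $R$.

Since the pieces are principal and $C_2$ is large,
\begin{equation}\label{blur}
r^{-1}\le R^{C_1}\Lambda\le\mu^{1/2}\min\{Y\delta^{-2},\lambda\mu^{n-2}\}.
\end{equation}
Fix $\xi^0$. Let $E$ be the set of $s\in S$ such that $\xi^0$ lies within $1/r$ of $\supp\widehat\cK_{\lambda,s}$. On $E$ we have $|\eta_2(s,\xi^0)|\le a_2:=CY\delta^{-2}$ and $|\eta_n(s,\xi^0)|\gtrsim\lambda$. For $j\ge3$ and a large constant $C'$, put
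\[
a_j=\frac{a_{j-1}}{C'\mu lW_j}=\frac{CY\lambda\mu^{n-j}}{X(C'l)^{j-2}W_3\cdots W_j}.
\]
With the first choice of $l$ we have $|\eta_n|>a_n$ on $E$. With the second, $a_j\ll\lambda\mu^{n-j}$ for $2\le j<n$. In that case $\mu>\mu_0$, because $\Lambda\delta=X\mu/\delta$ is large. So \eqref{lower} and \eqref{blur} show that at each point of $E$ some $|\eta_j|$ exceeds $a_j$. For either choice, Lemma~\ref{chain} a) gives $|E|\lesssim\mu l$.

Let $\Phi$ be a Schwartz function scaled to $Q$, with $|\Phi|\ge1$ on $Q$ and spectrum in $\{|\xi|\le1/r\}$. Put
\[
g_\lambda(z)=|Q|^{-1}\int|\Phi(x)|^2|f_\lambda(x-z)|^2\,dx .
\]
Then $\sum_\lambda g_\lambda\lesssim1$ and $|\nabla g_\lambda|\lesssim1/r$. Apply Plancherel's theorem, then Cauchy--Schwarz in $s$ using $|E|\lesssim\mu l$, and finally adaptedness. This gives
\begin{align*}
\fint_Q|v_\Lambda|^2&\lesssim\frac l{|Q|}\sum_\lambda\int_S\|\Phi\cdot(\cK_{\lambda,s}*f_\lambda)\|_2^2\,ds
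\lesssim2^{-k}l\sum_\lambda\int_S\int g_\lambda\,d|\cK_{\lambda,s}|\,ds\\
&\lesssim4^{-k}l\sum_\lambda\Big(\int(P_\delta*\one_S)(t)\,g_\lambda(\gamma(t))\,dt+|S|R^C\delta^2/r\Big).
\end{align*}
By the maximal theorem, the first terms sum to $O(\int\sup_{\delta\le1}P_\delta*\one_S)=O(|S|^{1-\eps})$. By \eqref{blur} we have $R^C\delta^2/r\le\mu^{1/4}$, so the second terms sum to $O(|S|)$. This proves both claims.

A further bound comes from \eqref{tube}. By \eqref{mult} and the identity $\mu^{-1/2}\delta^2/r=2^{-h}X\mu^{1/2}$,
\begin{equation}\label{sparse}
\Big(\fint_Q|v_\Lambda|^2\Big)^{1/2}\lesssim R^C(1+X)2^{-h/2}\qquad(h\ge0).
\end{equation}

\smallskip\noindent\textit{Interpolation.}
Consider the map $f\mapsto((\E_j|v_{2^{j+h}}|^2)^{1/2})_{j\ge0}$, with the measure $2^{j+h}dx$ on the $j$th copy of $\R^n$. Its $L^p$ norm is the quantity to be bounded. Note that $\frac12-\frac1p=\frac{n-2}p=1-\frac np$. Interpolating \eqref{L2} with \eqref{Linf}, the powers of $X$ and $Y$ cancel and we obtain the operator bound
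\[
2^{-k}(\log R)\,\tau_S^{-1/p}|S|^{(1-\eps)(1-n/p)}\lesssim2^{-k}(\log R)\,\cN_S\lesssim\cN R^{-c_0}\log R .
\]
Here we took $\eps=b-1/p$ and used $\tau_S|S|^{n-1}\le1$. This proves the lemma, with small $c$, when $X+2^h$ is at most a fixed power of $R$.

For $X\ge R^C$, the second choice of $l$ gives the bound $R^CX^{-c'}$ for some $c'>0$. For $h\ge0$, \eqref{sparse} gives $R^C(1+X)2^{-c'h}$. Use the former if $X\ge2^{c'h/2}$ and the latter otherwise. These cover the remaining range, since $\cN\ge1$.
\end{proof}

\subsection{Putting everything together}

\begin{proof}[Proof of Proposition~\ref{bil}]
By Lemma~\ref{err} we may replace $u$ by $u'$. Put $\mathfrak a_j=(\phi_j*|u_{\ge j}|^2)^{1/2}$, with $\phi_j$ as in the appendix. Minkowski's inequality and Lemmas~\ref{sharp} and~\ref{local} give
\[
\Big\|\Big(\sum_{j\ge0}\mathfrak a_j^2\Big)^{1/2}\Big\|_p\lesssim\sum_\pi\ \sum_{2^h>R^{-C_1}}\ \sum_{h'\ge h}\cN R^{-c_0/2}(1+X+2^{h'})^{-c}\|f\|\lesssim\cN\|f\| .
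\]
By Lemma~\ref{support},
\[
\one_G(D)|u'|^2=\one_G(D)\sum_{j\ge0}\Delta_j\big(|u'|^2-|u_{<j}|^2\big).
\]
By Cauchy--Schwarz, the $j$th summand is $O(\mathfrak a_j(\mathcal M|u'|^2)^{1/2}+\mathfrak a_j^2)$, where $\mathcal M$ is the Hardy--Littlewood maximal operator. The Littlewood--Paley inequality in $L^d$ and H\"older's inequality finish the proof.
\end{proof}

\section{Proof of the decoupling inequalities}\label{s:dec}

\subsection{Counting sign changes}

\begin{proof}[Proof of Lemma~\ref{thin}]
After splitting the family into three, we may assume that any two of its intervals are separated by two good intervals. Number the intervals from left to right.

Let $y=(y_1,\dots,y_d)$ solve $y_1'=0$ and $y_j'=-w_jy_{j-1}$, with $|y(0)|=1$. Up to signs and the order of the indices, this is a system \eqref{ode} of size $d$, with $y_d$ in the role of $\eta_1$. We have $(\sum_{j\le d}y_j\eta_j)'=y_dw_L\eta_L$. So if $\xi\in\Omega_I$, and $s\in I$ is the point in the definition of $\Omega_I$, then
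\begin{equation}\label{dual}
\sum_{j\le d}y_j(0)\xi_j=-\int_0^sy_d\,d\sigma_L+O(\rho).
\end{equation}

Let $m\in\{d,d+1\}$, and suppose two sums of $m$ such frequencies are equal. Let $s_1\le\dots\le s_m$ and $s_1'\le\dots\le s_m'$ be their points, lying in the intervals numbered $\iota_i$ and $\iota_i'$. Put $H=\sum_i(\one_{[0,s_i]}-\one_{[0,s_i']})$. By \eqref{dual},
\[
\int Hy_d\,d\sigma_L=O(\rho)\qquad\text{for every }y.
\]
The function $H$ is non-zero strictly between $s_i$ and $s_i'$, and it has no more sign changes than the sequence $(s_i-s_i')_i$.

Suppose $H$ has $e\le d-1$ sign changes. The solutions with $y_j=0$ for $j<d-e$ form a space of dimension $e+1$. Choose one for which $y_d$ vanishes at the $e$ sign changes. By Rolle's theorem these zeros are simple and there are no others, so we may arrange $Hy_d\ge0$. By Lemma~\ref{chain} b), $\int_I|y_d|\,d\sigma_L\gtrsim\kappa^d$ for all but $O(1)$ of the intervals. For small $\rho$ it follows that $\iota_i-\iota_i'=O(1)$ for every $i$.

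The only other possibility is that $m=d+1$ and the $s_i-s_i'$ strictly alternate in sign. In that case $\sum_i(-1)^i\iota_i=\sum_i(-1)^i\iota_i'$ forces $\iota=\iota'$. The alternating sum takes $O(K)$ values. Hence the spectra of the $m$-fold products of the $g_I$ overlap $O(1)$ times for $m=d$, and $O(K)$ times for $m=d+1$. Plancherel's theorem gives the first inequality of the lemma, and also
\begin{equation}\label{lossy}
\Big\|\sum_Ig_I\Big\|_{2d+2}^2\lesssim K^{1/(d+1)}\Big\|\sum_I|g_I|^2\Big\|_{d+1}.
\end{equation}

Let $D(K)$ be the supremum of $\|\sum g_I\|_{2d+2}^2$ over separated families of at most $K$ intervals with $\|g_I\|_{2d+2}\le1$. Take $K$ to be a power of a large integer $K_0$. Group the intervals into $K_0$ consecutive blocks of at most $K/K_0$ members, with convex hulls $J$. Put
\[
g_J=\sum_{I\subset J}g_I,\qquad Z_J=|g_J|^2-\sum_{I\subset J}|g_I|^2 .
\]
A frequency of $Z_J$ is a difference $\zeta=\xi-\xi'$ whose points $s,s'\in J$ are separated by two good intervals. Integrating \eqref{ode} twice shows that $\eta_{d-1}(s',\xi)$ and $\eta_{d-1}(s,\xi')$ are at least $\kappa^2/4$. Thus $\eta_{d-1}(\cdot,\zeta)$ has a zero in $J$.

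By Lemma~\ref{chain} c), some $\eta_j(\cdot,\zeta)$ then fails to have the same strict sign at the endpoints of $J$. This condition defines polyhedral sets with bounded overlap almost everywhere. Applying \eqref{lossy} to the $g_J$ and \eqref{flat} to the $Z_J$, we get
\[
D(K)\lesssim K_0^{1+\eps}D(K/K_0)+K_0K .
\]
For large $K_0$, iteration gives $D(K)\lesssim K^{1+2\eps}$.
\end{proof}

\subsection{Proof of Theorem~\ref{dec}}
We induct on $L$. In part a) we may assume $\omega_1,\omega_2\lesssim1$, so the estimate for one value of $c$ implies it for all smaller values.

\smallskip\noindent\textit{The case $L=2$.}
Here $\omega_1+\omega_2\ge1/B$. If $\omega_1\ge1/B$, use the triangle inequality. Otherwise $F_s=m_s(D)F_s$, where $m_s=\psi(\eta_1/\omega_1)(1-\psi(2B\eta_2))$. By Lemma~\ref{chain} a), $\sigma_2(\{s:m_s(\xi)\ne0\})\lesssim\omega_1$ for each $\xi$. Therefore, for arbitrary $F$,
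\[
\Big\|\int m_s(D)F_s\,ds\Big\|_p\lesssim\omega_1^{1/p}\|F\|_{p,1/p,2}.
\]
This holds for $p=2$ by Plancherel and Cauchy--Schwarz, for $p=\infty$ trivially, and in between by interpolation.

\smallskip
Now let $L\ge3$. We first prove a) for $p=2d+2$ and b) for $p=2d$, by the same argument.

\smallskip\noindent\textit{Reduction to normalised families.}
If $\max_{j\le d}|\eta_j(s,\xi)|$ is bounded below on $\spec F_s$, the conclusion follows from a) for $L-1$. For b) this uses $\mu\lesssim1$. When $\mu$ is large, the hypothesis forces $\omega_1\ge\mu^d/2$, so $\cC\gtrsim1$ and the triangle inequality suffices. Hence, for any fixed $\rho'>0$, we may replace $F_s$ by
\begin{equation}\label{cut}
\prod_{j\le d}\psi\big(\eta_j(s,D)/\rho'\big)F_s,
\end{equation}
with an error $O_{\rho'}(\cC\|F\|_{p,b,L})$.

Let $\rho$ be a small constant, chosen below. Call $F$ \emph{normalised} if, for all $s,t$ and all $\xi\in\spec F_s$,
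\[
|\eta_j(s,\xi)|\le1\quad(j\le d),\qquad|\eta_L(t,\xi)-1|\le\rho,\qquad|\eta_j(t,\xi)|\le1\quad(j>L).
\]
It suffices to treat normalised families. To see this, take $\ell\ll\rho B^{-2}$ and use \eqref{cut} with $\rho'\ll\ell^d/B$. Cut $[0,1]$ into intervals with all $\sigma_j(I)\le\ell$, and cut frequency space smoothly into balls of radius $\ell$. On each part, $\eta_L=\lambda+O(B\ell)$ for a constant $\lambda$ with $1/B\le|\lambda|\lesssim B$. Rescale with $\ell_2=\dots=\ell_n=\ell$, and dilate so that $\tilde\eta_j=\ell^{j-L}\eta_j/\lambda$. The result is normalised, and $\omega_1,\omega_2,\mu$ change only by constant factors.

\smallskip\noindent\textit{Induction on scales.}
Let $\cD$ be the best constant in the desired inequality, over all model curves and all normalised families with $\omega_1$ and $\mu$ above a fixed positive number. It is finite. Let $\nu_F$ be the measure on $[0,1]$ whose density is the integrand in the definition of $\|F\|_{p,b,L}$.

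Partition $[0,1]$ into $O(K)$ intervals with $\sigma_j(I)\le1/K$ and $\nu_F(I)\le\nu_F([0,1])/K$. Let $g_I$ be the integral over $I$ of \eqref{cut} with $\rho'=\rho$. Then $\spec g_I\subset\Omega_I$. For some $\kappa\le1/K$, put
\[
\ell_j=\max\{\sigma_j(I),\kappa\}\quad(2\le j\le L),\qquad\ell_j=1\quad(j>L),\qquad\varpi_I=\prod_{j=2}^LK\ell_j\le1 .
\]
Rescale $I$, and dilate so that $\tilde\eta_j=\eta_j/(\ell_{j+1}\cdots\ell_L)$ for $j\le d$ and $\tilde\eta_j=\eta_j$ for $j\ge L$. If $2\rho\le\kappa^d$, the new family is normalised. It satisfies the hypotheses with
\[
\tilde\omega_1=\frac{\omega_1}{\ell_2\cdots\ell_L},\qquad\tilde\omega_2=\frac{\omega_2}{\ell_3\cdots\ell_L},\qquad\tilde\mu=K\mu .
\]
In both cases $\tilde\cC\le K^{1/2-\eps}\varpi_I^{-1/p-c}\,\cC$. In case a) this uses $d(1/p+c)\le1/2-\eps$. The norm of the new family, including the factor $\ell_1$ from $ds$, is
\[
\lesssim\nu_F(I)^{1-db}(\ell_2\cdots\ell_L)^b\le K^{-1}\varpi_I^b\|F\|_{p,b,L}.
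\]
Consequently
\[
\|g_I\|_p\lesssim\cD K^{-1/2-\eps}\varpi_I^{\,b-1/p-c}\,\cC\|F\|_{p,b,L}.
\]

Take $c<b-1/p$. Bad intervals have $\varpi_I\le K\kappa$, and we choose $\kappa$ with $(K\kappa)^{b-1/p-c}\le1/K$. We then choose $\rho$ small in terms of $\kappa$. Sum the bad intervals by the triangle inequality and the good ones by Lemma~\ref{thin}. This gives
\[
\cD\lesssim K^{-\eps/2}\cD+C_K,
\]
with implicit constant independent of $K$, $\kappa$ and $\rho$. Taking $K$ large bounds $\cD$.

\smallskip\noindent\textit{Part a) for general $p$.}
We may assume that $b-1/p$ is small and that $\omega_1\ll B^{-d}$. Let $\mu_0$ be the least power of two with $\mu_0^d\ge\omega_1$, and let $\mu_1\sim1/B$ be a power of two with $2\mu_1<1/B$. Put $\Psi_\mu=\prod_{j=2}^d\psi(\eta_j/\mu^{L-j})$ and define $\chi_\mu$ as in \S\ref{s:crit}. The part $(1-\Psi_{\mu_1})F$ is covered by a) for $L-1$. On the rest, $|\eta_L|\ge1/B$.

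For $\mu_0\le\mu\le\mu_1$, let $m_s$ be the product of $\chi_\mu$ with
\[
\psi(|\xi|/B)\,\psi(\eta_1/\omega_1)\,\psi(\eta_2/\omega_2)\,\big(1-\psi(2B\eta_L)\big).
\]
On its support, $|\eta_1|\le2\omega_1\le2\mu^d$ and $|\eta_2|\le2\min\{\omega_2,\mu^{d-1}\}$. Keep $b-1/p$ fixed as $p$ varies. By the cases already proved, the operator $F\mapsto\int m_s(D)F_s\,ds$ has norm at most a constant times
\[
\omega_1^{1/p}\mu^{-\eps}\quad(p=2d),\qquad\omega_1^{1/p}\mu^{c/2}(\omega_1+\omega_2)^{c/2}\quad(p=2d+2),\qquad1\quad(p=\infty).
\]
Given $2d<p<\infty$, take $\eps$ small. Complex interpolation of the weighted mixed norms gives the bound $\omega_1^{1/p}\mu^{c'}(\omega_1+\omega_2)^{c'}$ for some $c'>0$. Summing over $\mu$ completes the induction. \qed

\appendix

\section{Summing the dyadic frequencies}

The arguments here follow Pramanik, Rogers and Seeger \cite{PRS}. Put $\phi_j(x)=2^{jn}(1+2^j|x|)^{-n-1}$, and recall that $\E_j$ averages over dyadic cubes of side $2^{-j}$.

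\begin{lemma}\label{sharp}
For $1<r<\infty$ and $g_j\ge0$,
\[
\Big\|\sum_{j\ge0}\phi_j*g_j\Big\|_r\lesssim\sum_{h\ge0}\Big(\sum_{j\ge0}\|\E_jg_{j+h}\|_r^r\Big)^{1/r}.
\]
\end{lemma}

\begin{proof}
We have $\phi_j*g_j\lesssim\phi_j*\E_jg_j$. By duality and the maximal theorem, it suffices to bound $H=\sum_j\E_jg_j$. The mean oscillation of $H$ on a dyadic cube of side $2^{-j}$ is at most $2\sum_{h\ge0}\E_jg_{j+h}$. For $j=0$ this also bounds the mean of $H$. Apply the Fefferman--Stein sharp function inequality on each unit cube, and bound the supremum over $j$ by an $\ell^r$ sum.
\end{proof}

Let $\Sigma=\gamma([-1,2])$. For a finite measure $\cK$, put $[\cK]=\int\min\{1,\dist(z,\Sigma)\}\,d|\cK|(z)$. Kernels of adapted multipliers satisfy $[\cK]\lesssim R^C\delta^2$. If $Q$ is a cube of side $r\le1$ and $\sum_\lambda|f_\lambda|^2\le1$, then
\begin{equation}\label{tube}
\Big(\fint_Q\sum_\lambda|\cK_\lambda*f_\lambda|^2\Big)^{1/2}\lesssim r^{-1/2}\sup_\lambda\|\widehat\cK_\lambda\|_\infty+r^{-1}\sum_\lambda[\cK_\lambda].
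\end{equation}
Indeed, the $r$-neighbourhood of $Q-\Sigma$ has measure $O(r^{n-1})$. Plancherel's theorem handles the restriction of $f$ to this set. The rest of $f$ only meets the parts of the kernels at distance at least $r$ from $\Sigma$.

\begin{lemma}\label{prs}
Let $2<p<\infty$. For dyadic $\lambda\ge1$, suppose that $\spec f_\lambda\subset\{|\xi|\le B\lambda\}$ and
\[
\lambda^{1/p}\|\cK_\lambda*f_\lambda\|_p\lesssim\mathsf A\|f_\lambda\|_p,\qquad\lambda^{1/2}\|\widehat\cK_\lambda\|_\infty+\lambda[\cK_\lambda]\lesssim\mathsf B .
\]
Then $\|(\lambda^{1/p}\cK_\lambda*f_\lambda)_\lambda\|\lesssim\mathsf A\log(2+\mathsf B/\mathsf A)\,\|f\|$.
\end{lemma}

\begin{proof}
Put $u_\lambda=\lambda^{1/p}\cK_\lambda*f_\lambda$, so that $|u_{2^j}|^2\lesssim\phi_j*|u_{2^j}|^2$. For $\lambda=2^{j+h}$, interpolate between \eqref{tube} and the $L^2$ bound. Together with the $L^p$ hypothesis, this gives
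\[
\|(\E_j|u_\lambda|^2)^{1/2}\|_p\lesssim\min\{\mathsf A,\ \mathsf B\,2^{-h(1/2-1/p)}\}\|f_\lambda\|_p .
\]
Apply Lemma~\ref{sharp} with $r=p/2$, and use $\sum_\lambda\|f_\lambda\|_p^p\le\|f\|^p$.
\end{proof}

\end{document}
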